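# Polylogarithmic flatness of height functions at every slope and in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sheffield conjectured that integer-valued height functions with a convex interaction have bounded fluctuations at every slope in dimension $d\ge3$. For the generalisation of the honeycomb dimer model to higher dimensions, the only bound available at a general slope has been the martingale bound, of order $\sqrt N$ in a box of side $N$. We prove the conjectured bound up to a polylogarithmic factor, for every convex interaction, at every temperature and slope, and in every dimension $d\ge2$. First, we use the level set tree of two independent samples to show that a height function on a torus cannot be deformed cheaply in two different directions. Second, we use a discrete Prékopa–Leindler inequality to show that a large variance would produce such deformations.

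## 1. Introduction

### 1.1. Background

How far does a random surface stray from the plane spanned by its boundary values? For height functions on $\mathbb Z^d$ with a convex interaction, the variance is expected to be at most logarithmic when $d=2$. When $d\ge3$, Sheffield conjectured that it is bounded at every slope [She, Section 10.2.2].

Most known results rely on a symmetry of the horizontal plane. They include the localisation of the solid-on-solid model for $d\ge3$ [BFL] and of Lipschitz functions in high dimension [Pel], the logarithmic bounds for planar Lipschitz functions [GM] and square ice [DHLRR], and the rigidity of the horizontal Ising interface in four and more dimensions [JL].

Much less is known for tilted surfaces. The planar dimer model is exactly solvable [KOS], and Caputo, Martinelli, and Toninelli [CMT] used this to prove that tilted lozenge tilings stay within polylogarithmic distance of their plane. Laslier and Lubetzky [LL] treat tilted two-dimensional interfaces at low temperature. For $d\ge3$, Adhikari, Gheissari, and Peled [AGP] proved Sheffield's conjecture when the slope vanishes in two coordinate directions in which the interaction is even and at low temperature. To our knowledge, no bound of order $N^{o(1)}$ was known at a general slope in any dimension $d\ge3$.

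### 1.2. The honeycomb dimer model and other height functions

The stepped surfaces of Linde, Moore, and Nordahl [LMN] extend the honeycomb dimer model to all dimensions. After an affine change of variables, they are the functions $f:\mathbb Z^d\to\mathbb Z$ whose increments along $e_1,\dots,e_d$ and $e_1+\dots+e_d$ belong to $\{0,1\}$. They also describe the zero-temperature Ising interface in $\mathbb Z^{d+1}$. Lammers [Lam] developed the structure theory of this model, and bounded the variance at a vertex by a multiple of its distance to the boundary. Lacoin [Lac] points to the lack of fluctuation estimates as an obstacle in the study of the dynamics.

Our arguments do not depend on the particular interaction. They cover equally the solid-on-solid model, the integer-valued Gaussian free field, Lipschitz functions, graph homomorphisms, and the six-vertex model with $c\ge\max(a,b)$.

### 1.3. The cluster swap on the torus

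The starting point is Sheffield's cluster swap [She], in the form found by Lammers [Lam, Sections 4–5]: the difference of two independent stepped surfaces is a simple random walk indexed by a random tree. We extend this description to all Lipschitz interactions and apply it on a torus. There, the interfaces that wind around the torus are all parallel to one another. As a result, the winding of the height function cannot be changed at small cost in two different directions. Log-concavity amplifies this constraint into a stretched exponential bound.

### 1.4. Main results

Our main result is Theorem 2.1. For any convex interaction, any slope $s$, and any finite domain $R$ with planar boundary values, it gives
$$\max_{x\in R}|f(x)-s(x)|\le C(\log|R|)^{8d+51}$$
with high probability, as well as a polylogarithmic bound on the variance. The roughness exponent is therefore zero at every slope and in every dimension $d\ge2$.

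For Lipschitz models the constant does not depend on the slope or on the temperature. For stepped surfaces, the variance identity of [Lam] then shows that only polylogarithmically many interfaces of the double model surround a vertex on average.

We do not prove that the variance is bounded for $d\ge3$, and the exponent of the logarithm is far from optimal. In dimension two a logarithmic factor is unavoidable [KOS].

### 1.5. Structure of the article

Section 2 contains the definitions, the main theorem, and the consequences of monotonicity and log-concavity. In Section 3 we construct the level set tree and derive two estimates from it. Section 4 treats Lipschitz interactions, and Section 5 removes the Lipschitz assumption.

## 2. Random height functions

This section fixes the setting and collects the tools that are valid for every convex interaction.

### 2.1. Interactions and boundary conditions

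Fix $d\ge2$ and a finite set $\mathcal E\subset\mathbb Z^d\setminus\{0\}$ which contains the standard basis. The edges of our graph are the pairs $(x,x+e)$ with $e\in\mathcal E$. Write $\partial R$ for the outer vertex boundary of $R$, and $\Pi_N:=\{-N,\dots,N\}^d$.

An *interaction* is a family of convex functions $V_e:\mathbb Z\to[0,\infty]$, $e\in\mathcal E$, each finite somewhere and tending to infinity at $\pm\infty$. Let $D_e\subset\mathbb R$ be the convex hull of $\{V_e<\infty\}$. For an integer $\ell\ge1$, the interaction is *$\ell$-Lipschitz* if $D_e\subset[-\ell,\ell]$ for all $e$.

A *height function* is a map $f:\mathbb Z^d\to\mathbb Z$ with $f(x+e)-f(x)\in D_e$ on every edge. A *slope* is a linear form on $\mathbb R^d$, and
$$\mathcal S:=\{s:s(e)\in D_e\text{ for all }e\in\mathcal E\}.$$
If a real function has its increments in the sets $D_e$, then its integer part is a height function. This applies to $\lfloor s+a\rfloor$ for $s\in\mathcal S$ and $a\in\mathbb R$.

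We use two kinds of boundary conditions.

- *Fixed.* For a finite set $R$ and a height function $b$, let $\Omega(R,b)$ be the set of height functions equal to $b$ outside $R$. The weight of $f$ is $\exp(-\sum V_e(f(x+e)-f(x)))$, the sum running over the edges incident to $R$. The normalised measure is $\mathbb P_R^b$.
- *Periodic.* For a full-rank lattice $\Lambda\subset\mathbb Z^d$, let $\Lambda^*$ be the set of slopes that are integral on $\Lambda$. For $p\in\Lambda^*$, let $\Omega(\Lambda,p)$ be the set of height functions for which $f-p$ is $\Lambda$-periodic. In the weight, the sum now runs over edges modulo $\Lambda$. Let $Z_p$ be the total weight of $\{f(0)=0\}$, and $\mathbb P_{\Lambda,p}$ the normalised measure on this set. Note that $Z_p>0$ if $p\in\mathcal S$.

In either setting, $Z(A)$ is the total weight of a set $A$ of configurations, and $B(u,t)$ is the set of configurations with $\|f-u\|_\infty\le t$. An *interval* is a set $\{h^-\le f\le h^+\}$ of positive and finite weight, where $h^\pm$ may take infinite values.

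### 2.2. The main theorem

**Theorem 2.1.** *Let $d\ge2$ and $\alpha:=8d+50$. For every interaction and every $s\in\mathcal S$, there is a constant $C$ such that*
$$\mathbb P_R^{\lfloor s\rfloor}\big(|f(x)-s(x)|\ge t(\log|R|)^\alpha\big)\le Ce^{-t/C}$$
*for all finite $R\subset\mathbb Z^d$ with $|R|\ge2$, all $x\in R$, and all $t\ge0$. If the interaction is $\ell$-Lipschitz, then $C$ depends only on $\mathcal E$ and $\ell$.*

The bound on the maximum in Subsection 1.4 follows by a union bound. From here until the end of Section 4, the letters $c$ and $C$ denote positive constants which depend only on $\mathcal E$ and may change from line to line.

### 2.3. Monotonicity

**Lemma 2.2.**

1. *The measure conditioned on an interval satisfies the FKG inequality. It is stochastically increasing in $h^-$, in $h^+$, and in the boundary values.*
2. *If $a_-\le b-b'\le a_+$ on $\partial R$, then $\mathbb P_R^b$ and $\mathbb P_R^{b'}$ can be coupled so that $a_-\le f-f'\le a_+$ on $R$.*

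These facts are standard; see [She, Chapter 8]. The first holds because the weights are log-supermodular. For the second, reveal the vertices one at a time, use the quantile coupling at each step, and apply the first part together with invariance under adding integers.

### 2.4. Log-concavity

We use the discrete Prékopa–Leindler inequality of Klartag and Lehec [KL], in the form of [HKS, Theorem 1.2]. It states that if $F_1,\dots,F_4:\mathbb Z^n\to[0,\infty)$ satisfy
$$F_1(x)F_2(y)\le F_3(\lfloor\tfrac{x+y}2\rfloor)\,F_4(\lceil\tfrac{x+y}2\rceil)\quad\text{for all }x,y,$$
then $\sum F_1\sum F_2\le\sum F_3\sum F_4$.

**Lemma 2.3.**

1. *Let $A_1,\dots,A_{2^j}$ be sets of configurations. The configurations within distance $j$ of some average $2^{-j}\sum_if_i$, with $f_i\in A_i$, have total weight at least $\prod_iZ(A_i)^{2^{-j}}$.*
2. *We have $Z_pZ_{p+2q}\le Z_{p+q}^2$ for all $p,q\in\Lambda^*$.*
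3. *Conditionally on an interval, $f(x)$ and $f(y)-f(x)$ have log-concave laws.*

*Proof.* Suppose that $f$ and $f'$ have increments $i$ and $i'$ on an edge. The increments of $\lfloor\frac{f+f'}2\rfloor$ and $\lceil\frac{f+f'}2\rceil$ on that edge are then $\lfloor\frac{i+i'}2\rfloor$ and $\lceil\frac{i+i'}2\rceil$, in some order. By convexity, the product of the two weights does not decrease. Hence $Z(A)Z(A')$ is at most the square of the weight of the set of rounded midpoints of $A$ and $A'$.

The first part follows by induction on $j$. For the second, apply the same argument to the values on a fundamental domain, with $f(0)=f'(0)=0$. For the third, let $A$ and $A'$ be two level sets of the random variable in question. $\square$

The *width* of a log-concave integer random variable $X$ is $\omega:=1/\max_j\mathbb P(X=j)$. It is elementary that $\omega$ is comparable to $1+\sqrt{\operatorname{Var}X}$, and that for any mode $m$,
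$$\mathbb P(|X-m|\ge t)\le Ce^{-ct/\omega}.\tag{2.4}$$
In particular, $\mathbb P(|X-a|\le w)\ge\frac12$ implies $\mathbb P(|X-a|\ge t)\le Ce^{-ct/(w+1)}$.

**Lemma 2.5.**

1. *Suppose that $Z(B(u_i,t))\ge z$ and $\|u_i-u_1\|_\infty\le K$ for $1\le i\le n$. Then $Z(B(u,t+C\log(nK+2)))\ge z$ for every convex combination $u$ of the $u_i$.*
2. *In the periodic setting, let $n:=|\mathbb Z^d/\Lambda|$, and let $u-p$ be periodic with oscillation at most $K$. Then $Z(B(p,t+C\log(n(K+1)+2)))\ge Z(B(u,t))$.*

*Proof.* For the first part, round the coefficients to multiples of $2^{-j}$, where $2^j\ge nK$. This changes $u$ by at most one, and Lemma 2.3(1) applies.

For the second part, the balls of radius $t$ around the functions $u(\cdot+z)-\lfloor p(z)\rfloor$ all have the same weight. The average of these functions over a fundamental domain is $p$ plus a constant. Apply the first part, and subtract an integer. $\square$

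### 2.5. Concentration near a single profile

The next lemma finds, inside an event which is not too costly, a small ball of comparable cost. It is close in spirit to Paouris's inequality for log-concave measures [Pao]. Let $n\ge2$ be the number of vertices of $R$ or of $\mathbb Z^d/\Lambda$.

**Lemma 2.6.** *Let $I$ be an interval, let $B_0=B(u_0,t)$ be nonempty, and let $\theta=2^{-i}$ with $1\le i\le t$. Write*
$$\Gamma(I):=\bigcup_{f\in I}B(\theta f+(1-\theta)u_0,\,2t).$$
*Suppose that $Z(\Gamma(I))\le e^\kappa Z(I)^\theta Z(B_0)^{1-\theta}$ for some $\kappa\ge1$. Then there is a height function $u\in I$ with*
$$Z\big(B(u,C\theta^{-1}t\log n)\big)\ge e^{-C\kappa}Z(I).$$

*Proof.* Set $\gamma:=5t/\theta$. Call an interval *wide* if, conditionally on it, some $f(x)$ has width at least $20\gamma$. Let $m$ be a median of this $f(x)$. We *split* the interval by intersecting it with $\{f(x)\le m-\gamma/2\}$ and with $\{f(x)\ge m+\gamma/2\}$. Each of the two resulting intervals retains at least a third of the weight.

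Start from $I$, and suppose that all intervals of the first $j$ generations can be split. We obtain $2^j$ intervals $I'$, each of weight at least $3^{-j}Z(I)$. Any two of them are separated by a gap $\gamma$ at some vertex. Since $\theta\gamma>4t$, the sets $\Gamma(I')\subset\Gamma(I)$ are disjoint. Lemma 2.3(1), applied to $I'$ and $2^i-1$ copies of $B_0$, gives
$$Z(\Gamma(I'))\ge3^{-j/2}Z(I)^\theta Z(B_0)^{1-\theta}.$$
Therefore $(2/\sqrt3)^j\le e^\kappa$, and so $j\le7\kappa$.

Some interval $I'\subset I$ of weight at least $3^{-7\kappa}Z(I)$ is thus not wide. By (2.4) and a union bound, half of its weight is carried by functions that are within $C\gamma\log n$ of the conditional mode at every vertex. Let $u$ be one of these functions. $\square$

## 3. The level set tree

Throughout this section the interaction is $\ell$-Lipschitz. For stepped surfaces, the tree of [Lam] has an edge for each interface between consecutive values of the difference of two samples. For a general interaction, we recover a tree by retaining only a sparse set of values.

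### 3.1. The skeleton and its lifts

Choose $\ell_0=\ell_0(\mathcal E)$ such that the graph becomes simply connected when all closed walks of length at most $\ell_0$ are filled in. Call these walks *short loops*, and set $k:=(2\ell_0+5)\ell$.

For a pair of height functions, write $S:=f_1+f_2$ and $g:=f_1-f_2$. Consider an edge in direction $e$ on which $S$ and $g$ have increments $\sigma$ and $j$. It contributes
$$\exp\big(-V_e(\tfrac{\sigma+j}2)-V_e(\tfrac{\sigma-j}2)\big)$$
to the weight of the pair. For $j$ of the parity of $\sigma$, this factor is even in $j$, nonincreasing in $|j|$, and zero for $|j|>2\ell$. It can therefore be written as $\sum_{m=0}^{2\ell}\pi_{e,\sigma}(m)1_{|j|\le m}$ with $\pi_{e,\sigma}\ge0$.

As in the Edwards–Sokal coupling, we add the variables $m=(m_{xy})$ to the configuration. They are periodic in the periodic setting. In the fixed setting, we put $m_{xy}=0$ on edges that are not incident to $R$.

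The *fold* of $g$ is $\bar g:=\operatorname{dist}(g,2k\mathbb Z)\in[0,k]$, and the *skeleton* is the triple $(S,m,\bar g)$. A *lift* of the skeleton is an integer function $g'$ with fold $\bar g$ such that $|g'(x)-g'(y)|\le m_{xy}$ on every edge. Every lift has the parity of $S$. All lifts which respect the boundary conditions yield pairs of height functions with the same weight, namely the product of the factors $\pi_{e,\sigma}(m_{xy})$.

Call an edge $xy$ an *even wall* if $\bar g(x)+\bar g(y)\le m_{xy}$, and an *odd wall* if $2k-\bar g(x)-\bar g(y)\le m_{xy}$. By the choice of $k$, no short loop contains walls of both kinds, and no edge is of both kinds. Define three families of vertex sets:

- the *even nodes* are the connected components left after deleting the odd walls;
- the *odd nodes* are the connected components left after deleting the even walls;
- the *clusters* are the connected components left after deleting all walls.

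Let $\mathcal T$ be the graph on the nodes in which each cluster is an edge, joining the even node and the odd node that contain it. Write $\nu_x$ and $\nu'_x$ for the even and the odd node containing $x$.

**Lemma 3.1.** *The graph $\mathcal T$ is a tree.*

*Proof.* Adjacent vertices share a node, so $\mathcal T$ is connected. Map each vertex to the midpoint of the $\mathcal T$-edge given by its cluster. Map each wall to the path through the node of the same parity that contains it, and every other edge to a constant path.

A short loop is mapped into the star of a single node. Hence every closed walk has a contractible image. On the other hand, any cycle of $\mathcal T$ is homotopic to the image of a closed walk: pick a vertex in each of its clusters, and join consecutive vertices inside the node between them. So $\mathcal T$ has no cycles. $\square$

If $\bar g(x)=k$, then every edge at $x$ is an odd wall, so that $\nu_x=\{x\}$ is a leaf of $\mathcal T$. Similarly $\nu'_x$ is a leaf if $\bar g(x)=0$. Call these leaves *idle*. A *labelling* is a graph homomorphism $G:\mathcal T\to\mathbb Z$ which is even on the even nodes.

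**Lemma 3.2.** *The lifts are exactly the functions*
$$g^G(x):=kG(\nu_x)+\big(G(\nu'_x)-G(\nu_x)\big)\bar g(x),$$
*where $G$ is a labelling. Two labellings give the same lift if and only if they agree away from the idle nodes. Moreover, $|g^G(x)-kG(\nu)|\le k$ whenever $x\in\nu$.*

*Proof.* The last claim is immediate, and $g^G$ has fold $\bar g$. On an edge which is not a wall, $g^G$ has the same absolute increment as $\bar g$. On an even wall the absolute increment is at most $\bar g(x)+\bar g(y)$, and on an odd wall it is at most $2k-\bar g(x)-\bar g(y)$. So $g^G$ is a lift.

Conversely, let $g'$ be a lift. If $\bar g(x)<k$, then $g'(x)$ has a unique nearest even multiple of $k$. This multiple is the same at both ends of an edge which is not an odd wall, since otherwise $|g'(x)-g'(y)|\ge2k-\bar g(x)-\bar g(y)>m_{xy}$. This determines $G$ on the even nodes which are not idle. The odd nodes are treated in the same way. At an idle node, both possible labels give the same function. $\square$

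### 3.2. Fixed boundary conditions

**Proposition 3.3.** *Let $W$ be the standard deviation of $f(x)$ under $\mathbb P_{\Pi_N}^b$. For $a\in\mathbb R$ and $Ck\le A\le cW^2/k$,*
$$\mathbb P_{\Pi_N}^b(|f(x)-a|\ge A)\ge c\,e^{-CA^2/W^2}.$$

*Proof.* Take two independent samples. The complement of $\Pi_N$ lies in one even node, the root. By Lemma 3.2, conditionally on the skeleton we may write $g=g^G$, where $G$ is a simple random walk indexed by $\mathcal T$ that vanishes at the root. Let $J$ be the distance from the root to $\nu_x$.

The range of $A$ is empty unless $W/k$ is large. We have $\mathbb E\,g(x)^2=2W^2$, and $\mathbb E\,g(x)^4\le CW^4$ by (2.4). Therefore
$$\mathbb EJ=\mathbb E\,G(\nu_x)^2\ge cW^2/k^2,\qquad\mathbb EJ^2\le\mathbb E\,G(\nu_x)^4\le CW^4/k^4.$$
By the Paley–Zygmund inequality, $J\ge J_0:=cW^2/k^2$ with probability at least $c$.

A simple random walk with at least $J_0$ steps ends above $y\in[0,J_0/4]$ with probability at least $ce^{-Cy^2/J_0}$. Take $y=2A/k+1$. Then $g(x)\ge2A$, which forces $|f_i(x)-a|\ge A$ for one of the two samples. $\square$

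### 3.3. Periodic boundary conditions

Let $p\in\mathcal S\cap\Lambda^*$. Let $f_1$ and $f_2$ be independent with law $\mathbb P_{\Lambda,p}$, and add to $f_1$ an independent uniform element of $\{0,\dots,2k-1\}$. The group $\Lambda$ acts on $\mathcal T$ and preserves the parity of the nodes.

A finitely generated abelian group acting on a tree without inversions either fixes a vertex, or translates an invariant line through a nonzero homomorphism to $\mathbb Z$ [Ser, Section I.6.5]. In the second case, write this homomorphism as $2Jq$, with $J\ge1$ and $q\in\Lambda^*$ primitive. The form $q$ is defined up to sign. Let $\mathcal A_q$ be the event that the second case occurs with the form $\pm q$.

**Lemma 3.4.** *For primitive $q\in\Lambda^*$ and $j\ge1$,*
$$\frac{Z_{p+kjq}\,Z_{p-kjq}}{Z_p^2}=\mathbb E\left[1_{\mathcal A_q}\binom{2J}{J+j}\Big/\binom{2J}{J}\right].$$

*Proof.* For $r\in\Lambda^*$, consider the pairs in $\Omega(\Lambda,p+kr)\times\Omega(\Lambda,p-kr)$, modulo addition of constants $(a,a')$ with $a\equiv a'\bmod2k$. Their total weight is $2kZ_{p+kr}Z_{p-kr}$. In this quotient, $S$ is counted modulo $2\mathbb Z$ and $g$ modulo $2k\mathbb Z$.

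The functions $S-2p$, $m$, and $\bar g$ are periodic for every $r$, and the weight of a skeleton does not involve $r$. Only the number of admissible lifts depends on $r$. By Lemma 3.2, up to a factor which accounts for the idle nodes and does not depend on $r$, this is the number of labellings modulo $2\mathbb Z$ with
$$G(\nu+v)=G(\nu)+2r(v)\qquad\text{for all }v\in\Lambda.$$

The labellings that satisfy this for some $r$ correspond to the $\Lambda$-invariant orientations of $\mathcal T$. If $\Lambda$ fixes a node, then every such orientation has $r=0$. Otherwise the edges of the invariant line form $2J$ orbits, and an orientation in which $J+j$ of these orbits point forward has $r=jq$. The proportion of such orientations is $4^{-J}\binom{2J}{J+j}$. Comparing $r=jq$ with $r=0$, skeleton by skeleton, gives the formula. $\square$

Let $v_1,\dots,v_d$ be a basis of $\Lambda$ with dual basis $q_1,\dots,q_d$. Write $\eta_i(x):=\operatorname{dist}(q_i(x),\mathbb Z)$, and define
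$$\mathcal B_i(\Theta):=\Big\{\min_{\eta_i\le1/8}g-\max_{\eta_i>3/8}g\ge\Theta\Big\}.$$
The following theorem is the only place where the proof needs two different directions.

**Theorem 3.5.** *Suppose that $|q_i(e)|\le1/(100d)$ for all $i$ and all $e\in\mathcal E$. Then for every $\Theta\ge0$,*
$$\min_{i\in\{1,2\}}\mathbb P(\mathcal B_i(\Theta))\le C\exp(-c\sqrt{\Theta/\ell}).$$

*Proof.* We may assume that $\Theta\ge4k$. We first claim that $\mathcal B_i(\Theta)$ implies $\mathcal A_{q_i}$ with $J\ge\Theta/(2k)$.

Call the slabs that make up $\{\eta_i\le1/8\}$ *high*, and those that make up $\{\eta_i>3/8\}$ *low*. Write $g=g^G$. By Lemma 3.2, the label of a node meeting a high slab exceeds the label of a node meeting a low slab by at least $\Theta/k-2\ge\Theta/(2k)$.

The geodesic of $\mathcal T$ from $\nu_0$ to $\nu_0+nv_i$ can be followed, node by node, by a walk from $0$ to $nv_i$. This walk passes between high and low slabs at least $2n$ times. The geodesic thus has length at least $n\Theta/k$. Letting $n\to\infty$ shows that $\Lambda$ translates a line, and that $2J|q(v_i)|\ge\Theta/k$.

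For $i'\ne i$, there is a $v_{i'}$-periodic path inside a high slab, and another one inside a low slab. The nodes meeting these two paths form two disjoint subtrees, each invariant under $v_{i'}$. If $q(v_{i'})$ were nonzero, both subtrees would contain the line. Hence $q=\pm q_i$, and the claim follows.

The events $\mathcal A_{q_1}$ and $\mathcal A_{q_2}$ are disjoint, so $\mathbb P(\mathcal A_{q_i})\le\frac12$ for some $i\in\{1,2\}$. Lemma 3.4 with $j=1$ gives $Z_{p+kq_i}Z_{p-kq_i}\le\frac12Z_p^2$. By Lemma 2.3(2), whenever $j$ is a power of two,
$$Z_{p+kjq_i}Z_{p-kjq_i}\le2^{-j}Z_p^2.$$
Let $j$ be the largest power of two with $j^2\le\Theta/(4k)$. The ratio of binomial coefficients in Lemma 3.4 is at least $1-j^2/J$, which is at least $\frac12$ on $\mathcal B_i(\Theta)$. Therefore $\mathbb P(\mathcal B_i(\Theta))\le2^{1-j}$. $\square$

## 4. Lipschitz interactions

We now prove the main estimate for boxes. The Lipschitz constant is allowed to grow with the box, which is needed in Section 5.

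**Theorem 4.1.** *There is a constant $N_0=N_0(\mathcal E)$ such that for $N\ge N_0$, $\ell\le(\log N)^2$, any $\ell$-Lipschitz interaction, and any $s\in\mathcal S$,*
$$\mathbb P_{\Pi_N}^{\lfloor s\rfloor}\big(\|f-s\|_\infty\le C(\log N)^\alpha\big)\ge\tfrac12.$$

### 4.1. Reduction to the variance

Fix $\ell$. Let $W(N)$ be the supremum of the standard deviation of $f(x)$ under $\mathbb P_{\Pi_N}^{\lfloor s\rfloor}$, over all $\ell$-Lipschitz interactions, all $s\in\mathcal S$, and all $x$. Clearly $W(N)\le C\ell N$.

**Lemma 4.2.** *If $N$ is large and $\ell\le N$, then $\|f-s\|_\infty\le C(W(N)+\ell)\log N$ with $\mathbb P_{\Pi_N}^{\lfloor s\rfloor}$-probability at least $\frac12$.*

*Proof.* By (2.4), each $f(x)$ is within $t:=C(W(N)+1)\log N$ of its mean, except with probability $N^{-10d}$. It remains to show that $|\mathbb Ef(x)-s(x)|\le t+C_1\ell$ for a large constant $C_1$. Suppose that $\mathbb Ef(x)>s(x)+t+C_1\ell$; the other sign is treated in the same way.

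The vertices of the polytope $\mathcal S$ have a common denominator which depends only on $\mathcal E$. Let $n\le CN$ be a multiple of it, so large that $\Pi_N\cup\partial\Pi_N$ embeds in the torus with $\Lambda=n\mathbb Z^d$. Write $s$ as a convex combination of $d+1$ vertices and round the coefficients. This gives $p\in\mathcal S\cap\Lambda^*$ with $|p-s|\le C\ell/n$.

Work in $\Omega(\Lambda,p)\cap\{f\ge p\}$. Fix a vertex $z$, and condition on the values outside $z-x+\Pi_N$. By Lemma 2.2, the conditional probability that $f(z)<p(z)+1$ is at most $N^{-10d}$. It is zero unless $f-p\le C\ell N$ at a given vertex outside this box. Hence
$$Z\big(f\ge p,\ f(z)<p(z)+1\big)\le N^{-10d}\cdot C\ell N\,Z_p.$$
Every configuration has exactly one vertical shift with $\min(f-p)\in[0,1)$. Summing over $z$ gives $Z_p\le Cn^dN^{2-10d}Z_p$, which is absurd. $\square$

### 4.2. Proof overview

By Lemma 4.2, it suffices to prove that $W(N)\le(\log N)^{\alpha-1}$ whenever $N\ge N_0$ and $\ell\le(\log N)^2$. Suppose that this fails at some $N_1\ge N_0$, and choose $N\ge N_1$ to maximise $W(N)/N^2$. Write
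$$L:=\log N,\qquad W:=W(N),\qquad N^+:=N\lceil L\rceil,\qquad w:=L^4W.$$
Then $\ell\le L^2$, $W\ge L^{\alpha-1}$, and $W(N^+)\le4L^2W$. All inequalities below hold once $N_0$ is large enough.

Fix an interaction, a slope $s$, and a vertex $x$ at which the standard deviation in $\Pi_N$ is at least $W/2$. Write $\mathbb P^+:=\mathbb P_{\Pi_{N^+}}^{\lfloor s\rfloor}$. By Lemma 4.2, the ball $B(s,w)$ has probability at least $\frac12$ in both $\Pi_N$ and $\Pi_{N^+}$.

The *cost* of an event is minus the logarithm of its probability. First, we find a deterministic profile which is much higher than $w$, and which the surface follows at polylogarithmic cost. Second, we average its translates to obtain a round bump over an ellipsoid. Third, we use this bump on a torus adapted to the ellipsoid, and show that $\mathcal B_1$ and $\mathcal B_2$ both have polylogarithmic cost. This contradicts Theorem 3.5.

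### 4.3. Construction of a bump

**Lemma 4.3.** *There is a function $u:\mathbb Z^d\to\mathbb R$ which vanishes outside $\Pi_N$, satisfies $|u(y)-u(y')|\le C\ell|y-y'|$, and has $A:=\|u\|_\infty\ge L^{10}W$, such that*
$$\mathbb P^+\big(B(s+u(\cdot-z),CLw)\big)\ge e^{-CL^{20}}\qquad\text{whenever }z+\Pi_N\subset\Pi_{N^+}.$$

*Proof.* By Proposition 3.3, one of the two intervals $\{\pm(f(x)-s(x))\ge L^{10}W\}$ has probability at least $e^{-CL^{20}}$ in $\Pi_N$. Apply Lemma 2.6 to this interval, with $\theta=\frac12$ and $B_0=B(s,w)$. Its hypothesis holds with $\kappa=CL^{20}$, because $\Gamma(I)$ has probability at most one. We obtain a height function $s+u$ whose ball of radius $CLw$ has probability at least $e^{-CL^{20}}$. Redefine $u$ to be zero outside $\Pi_N$, which changes it by at most one.

With $\mathbb P^+$-probability at least $\frac12$, the values outside $z+\Pi_N$ are within $w$ of $s$. Given such values, Lemma 2.2(2) couples the surface in $z+\Pi_N$ to a translate of the surface in $\Pi_N$, up to an error $w+2$. $\square$

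We may assume that $\max u=A$. Otherwise apply the map $f\mapsto-f$, which reflects the interaction and the slope and preserves the conclusion of Lemma 4.3.

**Lemma 4.4.** *There is a Euclidean norm $\|\cdot\|$, whose unit ball $E$ has diameter at most $CN$, and there are numbers $H$ and $H'=CLH$ with $cL^7W\le H\le C\ell N$, such that the following hold.*

1. *We have $\|e\|\le2\ell/H$ for all $e\in\mathcal E$.*
2. *If a slope $p$ satisfies $|p(y)-s(y)|\le\|y\|$ for all $y$, then $p\in\mathcal S$.*
3. *For such $p$, for $z\in\mathbb Z^d$, and for $a\in\mathbb R$, the event*
$$\{f\le p+a+H'\text{ on }z+E\}\cap\{f\ge p+a+H\text{ on }z+L^{-1}E\}$$
*has probability at least $e^{-CL^{20}}$ in the domain $(z+E)\cap\mathbb Z^d$ with boundary values $\lfloor p+a\rfloor$.*

*Proof.* Extend $u$ to $\mathbb R^d$ by $u(y):=u(\lfloor y\rfloor)$. Let $u_\Sigma$ be its convolution with the centred Gaussian density of covariance $\Sigma$, and write $|y|_\Sigma^2:=y^T\Sigma^{-1}y$. Set $\Delta:=A/(16dL)$. Choose $(y_0,\Sigma)$ to maximise
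$$u_\Sigma(y_0)+\Delta\log\det\Sigma\qquad\text{over }y_0\in\mathbb R^d,\quad\mathrm{Id}\preceq\Sigma\preceq N^4\,\mathrm{Id}.$$

The second term lies in $[0,A/4]$, and the value $A-C\ell$ can be reached with $\Sigma=\mathrm{Id}$. The maximum is therefore attained, and $\mu:=u_\Sigma(y_0)\ge A/2$. The Gaussian centred at $y_0$ thus gives mass at least $\frac12$ to $[-N,N+1]^d$. It follows that $|y_0|\le CN$ and $\Sigma\preceq CN^2\,\mathrm{Id}$.

In particular, we may replace $\Sigma$ by $\Sigma+tyy^T$ for small $t>0$. Differentiating at $t=0$ and using the heat equation gives
$$\tfrac12\partial_y^2u_\Sigma(y_0)+\Delta|y|_\Sigma^2\le0\qquad\text{for all }y.$$
Moreover $\nabla u_\Sigma(y_0)=0$, and $|\partial_y^ju_\Sigma|\le CA|y|_\Sigma^j$ everywhere for $j=2,3$. Put $r:=c/L$ with $c$ small, and define $\|y\|:=|y|_\Sigma/r$ and $H:=\Delta r^2/4$. Then $H$ is of order $A/L^3$, and Taylor's formula gives
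$$\mu-CLH\|y\|^2\le u_\Sigma(y_0+y)\le\mu-2H\|y\|^2\qquad\text{for }\|y\|\le1.\tag{4.5}$$

On $\mathbb Z^d$, the function $u_\Sigma$ is a convex combination of lattice translates of $u$. The translates that are not covered by Lemma 4.3 have total mass at most $e^{-cL^2}$, so discarding them causes an error of at most one. Lemma 2.5(1) now yields
$$\mathbb P^+(B(s+u_\Sigma,\rho))\ge e^{-CL^{20}},\qquad\text{where }\rho:=CLw\le CH/L^2.$$

Let $z_0:=\lfloor y_0\rfloor$ and $R:=(z_0+E)\cap\mathbb Z^d$, so that $R\subset\Pi_{N^+}$. The function $u_\Sigma$ changes by at most $C\ell\le\rho$ over bounded distances. By (4.5), every $f\in B(s+u_\Sigma,\rho)$ satisfies
$$\begin{aligned}
f-s&\le\mu+2\rho&&\text{on }R,\\
f-s&\ge\mu-H/4&&\text{on }z_0+L^{-1}E,\\
\mu-CLH\le f-s&\le\mu-2H+2\rho&&\text{on }\partial R.
\end{aligned}\tag{4.6}$$

Take one such $f$, fix $e\in\mathcal E$, and let $j$ be the least integer with $j\|e\|>1$. Then $f-s$ drops by at least $H$ from $z_0$ to each of the vertices $z_0\pm je\in\partial R$. Hence $s(e)\pm H/j\in D_e$. This forces $j\ge H/\ell$, which gives the first claim. It also gives the second, because $H/j\ge H\|e\|/2\ge\|e\|$.

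For the third claim, we may translate so that $z=z_0$. Conditioning $\mathbb P^+$ on the values outside $R$, we find boundary values $b$ for which (4.6) has $\mathbb P_R^b$-probability at least $e^{-CL^{20}}$. On $R\cup\partial R$, the function $p-s$ is within $2$ of a constant. Couple $f\sim\mathbb P_R^b$ with $f'\sim\mathbb P_R^{\lfloor p+a\rfloor}$ by Lemma 2.2(2). The third line of (4.6) shows that on $R$,
$$2H-2\rho-5\le(f'-p-a)-(f-s-\mu)\le CLH.$$
The first two lines of (4.6) then imply the required event for $f'$. $\square$

### 4.4. Transfer to a torus

Let $M$ be the least multiple of $24$ exceeding $L^3$. For each $i$, let $v_i\in\mathbb Z^d$ be a lattice point nearest to $M$ times the $i$-th semi-axis of $E$. By Lemma 4.4(1), the rounding error has norm at most $C\ell/H$. The $v_i$ therefore span a full-rank lattice $\Lambda$, and the dual basis satisfies $|q_i(y)|\le2\|y\|/M$. In particular, the hypothesis of Theorem 3.5 holds.

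The slope $p:=\sum_i\lfloor s(v_i)\rfloor q_i$ belongs to $\Lambda^*$ and satisfies the condition in Lemma 4.4(2). We work in $\Omega(\Lambda,p)$. The torus has at most $N^{2d}$ vertices, and $f-p$ always has oscillation at most $N^2$. Set $\kappa:=L^{4d+20}$.

**Lemma 4.7.** *Let $I=\{h^-\le f-p\le h^+\}$ be an interval, and let $U\subset\mathbb Z^d$ be periodic. Suppose that $h^-\ge a$ and $h^+\ge a+H'$ at all vertices within $\|\cdot\|$-distance $3$ of $U$. Then*
$$Z\big(I\cap\{f-p\ge a+H\text{ on }U\}\big)\ge e^{-C\kappa}Z(I).$$

*Proof.* The torus is covered by at most $(CML)^d\le CL^{4d}$ sets $z+L^{-1}E$ with $z\in\mathbb Z^d$. Consider one that meets $U$. The set $z+E$ and its boundary embed in the torus. Condition on $I$ and on the values outside $z+E$. By Lemma 2.2(1), the resulting law dominates the law with boundary values $\lfloor p+a\rfloor$ conditioned on $f\le p+a+H'$.

By Lemma 4.4(3), the increasing event that $f-p\ge a+H$ on $z+L^{-1}E$ therefore has probability at least $e^{-CL^{20}}$ given $I$. The FKG inequality completes the proof. $\square$

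So far we have no control over the fluctuations on this torus. The next lemma shows that they can be suppressed at polylogarithmic cost. Let $h:=C_2LH'$, where $C_2$ is a large constant.

**Lemma 4.8.** *We have $Z(B(p,h))\ge e^{-CL^3\kappa}Z_p$.*

*Proof.* Write $F(t):=\log Z(B(p,t))$. For $t\ge H'$, apply Lemma 4.7 with $I=B(p,t)$, $U=\mathbb Z^d$, and $a=-t$. After subtracting an integer from $f$, we find that $F(t-H/3)\ge F(t)-C\kappa$. Since $h\le CL^2H$, iteration gives
$$F(2h)\le F(H')+CL^2\kappa.\tag{4.9}$$

Now let $h\le t\le N^2$, and choose $\theta=2^{-i}$ with $h/4<\theta t\le h/2$. Apply Lemma 2.6 with $I=B(p,2t)$ and $B_0=B(p,H')$. We have $\Gamma(I)\subset B(p,2h)$ and $Z(I)\ge Z(B_0)$. By (4.9), the hypothesis of that lemma holds with exponent $CL^2\kappa$.

We obtain a ball of weight at least $\exp(F(2t)-CL^2\kappa)$. Its radius is $C\theta^{-1}H'L$, which is at most $t/2$ if $C_2$ is large. Recentring this ball with Lemma 2.5(2) gives
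$$F(t)\ge F(2t)-CL^2\kappa.$$
Apply this inequality at most $CL$ times, starting from $t=h$, and use $F(N^2)\ge\log Z_p$. $\square$

*Proof of Theorem 4.1.* Fix $i\in\{1,2\}$. For $0\le j\le M/24$, let $U_j:=\{\eta_i\le3/8-6j/M\}$. Define the intervals
$$\begin{aligned}
I_0&:=\{f-p\ge-h\text{ everywhere, and }f-p\le h\text{ on }\{\eta_i>3/8\}\},\\
I_j&:=I_{j-1}\cap\{f-p\ge-h+jH\text{ on }U_j\}.
\end{aligned}$$
All vertices within distance $3$ of $U_j$ belong to $U_{j-1}$, where there is no upper constraint. Lemma 4.7 gives $Z(I_j)\ge e^{-C\kappa}Z(I_{j-1})$. Since $I_0\supset B(p,h)$, Lemma 4.8 implies that
$$Z(I_{M/24})\ge e^{-CL^3\kappa}Z_p.$$

A configuration has at most $2h+1\le e^{CL}$ vertical shifts in $I_0$. For two independent samples from $\mathbb P_{\Lambda,p}$, the following event therefore has probability at least $e^{-CL^3\kappa}$: a shift of $f_1$ lies in $I_{M/24}$, and a shift of $f_2$ lies in $B(p,h)$. On this event,
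$$\min_{\eta_i\le1/8}g-\max_{\eta_i>3/8}g\ge MH/24-4h\ge H.$$
Thus $\mathbb P(\mathcal B_i(H))\ge\exp(-CL^{4d+23})$ for both $i=1$ and $i=2$.

On the other hand, $H/\ell\ge W\ge L^{8d+49}$. By Theorem 3.5, one of these two probabilities is at most $C\exp(-cL^{4d+24})$. This is a contradiction for large $N$. $\square$

## 5. General interactions

It remains to remove the Lipschitz assumption. We truncate the interaction on a large torus, where translation invariance controls the increments. Constants may now depend on the interaction and on the slope.

**Proposition 5.1.** *For every interaction, every $s\in\mathcal S$, and all large $N$,*
$$\mathbb P_{\Pi_N}^{\lfloor s\rfloor}\big(\|f-s\|_\infty\le C(\log N)^\alpha\big)\ge\tfrac12.$$

*Proof.* If $s(e)$ is an endpoint of $D_e$ for some $e$, then $\lfloor s\rfloor$ is the only configuration. We may thus assume that each $s(e)$ lies in the interior of $D_e$.

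Let $n:=N^{4d}$ and $\Lambda:=n\mathbb Z^d$, and choose $p\in\Lambda^*$ with $|p-s|\le C/n$. Let $\ell:=\lfloor(\log N)^2\rfloor$. Write $\hat Z$ for weights in the truncated interaction, in which $V_e$ is set to $\infty$ outside $[-\ell,\ell]$.

*Step 1: truncation.* Let $\mathcal H$ be minus the logarithm of the weight. The configuration $\lfloor p\rfloor$ shows that $Z_p\ge e^{-Cn^d}$. Keeping only the edges of a spanning tree of the torus shows that $\sum_{f(0)=0}e^{-\mathcal H/2}\le e^{Cn^d}$. By Jensen's inequality, $\mathbb E_{\Lambda,p}\mathcal H\le Cn^d$.

Each $V_e$ grows at least linearly. By translation invariance, every increment thus has bounded expected absolute value. Its law is log-concave, so it has exponential tails. A union bound gives $\hat Z_p\ge Z_p/2$.

*Step 2: crude flatness.* The values of a truncated configuration on a grid of spacing $\sqrt n$ determine it up to an error $C\ell\sqrt n$. If $f(0)=0$, there are at most $\exp(Cn^{d/2}\log n)$ choices for these values. Take the choice of largest weight and recentre with Lemma 2.5(2). With $t:=n^{3/5}$, this gives
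$$\hat Z(B(p,t))\ge\exp(-Cn^{d/2}\log n)\,\hat Z_p.$$

*Step 3: fixing the boundary.* Let $\Pi:=\Pi_{\lfloor n/2\rfloor-C}$, so that $\Pi\cup\partial\Pi$ embeds in the torus. Put
$$\psi(x):=\varepsilon\operatorname{dist}(x,\mathbb Z^d\setminus(\Pi+\Lambda)),\qquad b^\pm:=\lfloor p\pm\psi\rfloor.$$
For a small constant $\varepsilon$, these are height functions with bounded energy on every edge. The map $f\mapsto(f\wedge b^+)\vee b^-$ sends $B(p,t)$ to configurations which equal $\lfloor p\rfloor$ outside $\Pi$.

This map changes at most $Ctn^{d-1}$ values. Each new increment lies between the least and the greatest of the corresponding increments of $f$, $b^+$, and $b^-$. By convexity, the energy of an edge increases by at most $C$. The map is at most $(2t+1)^{Ctn^{d-1}}$-to-one. Hence the configurations which equal $\lfloor p\rfloor$ outside $\Pi$ have truncated weight at least $\exp(-n^{d-1/3})\hat Z_p$.

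By Theorem 4.1, half of this weight lies in $B(p,w)$, where now $w:=C(\log N)^\alpha$. Together with Step 1, this yields
$$Z(B(p,w))\ge\tfrac14\exp(-n^{d-1/3})\,Z_p.\tag{5.2}$$

*Step 4: conclusion.* Suppose that $\|f-s\|_\infty\le2w+C$ has probability less than $\frac12$ under $\mathbb P_{\Pi_N}^{\lfloor s\rfloor}$. Place $c(n/N)^d=cn^{d-1/4}$ disjoint and nonadjacent translates of $\Pi_N$ in the torus. Condition on values outside these boxes which are within $w$ of $p$. The boxes are then independent. By Lemma 2.2(2), in each of them $f$ stays within $w$ of $p$ with probability less than $\frac12$. Therefore
$$Z(B(p,w))\le2^{-cn^{d-1/4}}(2w+1)Z_p,$$
which contradicts (5.2) for large $N$. $\square$

*Proof of Theorem 2.1.* Only the connected component of $x$ in $R$ matters. After a translation, it is contained in $\Pi_N$ with $N=C|R|$, where the constant is so large that Proposition 5.1 applies. The translation changes the boundary values by at most one, up to an integer constant.

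Condition the measure in $\Pi_N$ on the values outside this component. We find boundary values within $w:=C(\log N)^\alpha$ of $s$, under which $|f(x)-s(x)|\le w$ with probability at least $\frac12$. By Lemma 2.2(2),
$$\mathbb P_R^{\lfloor s\rfloor}(|f(x)-s(x)|\le2w+2)\ge\tfrac12.$$
The law of $f(x)$ is log-concave, so (2.4) gives the exponential tail. For an $\ell$-Lipschitz interaction, use Theorem 4.1 in place of Proposition 5.1. The constants then depend only on $\mathcal E$ and $\ell$. $\square$
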